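\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Schr\"odinger means of order less than one]{Sharp pointwise convergence of sequential Schr\"odinger means of order less than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider almost everywhere convergence of $e^{it(-\Delta)^{\alpha/2}}f$ for $f\in H^s(\R^d)$ and $0<\alpha<1$. In the plane we determine the critical regularity. It is $\alpha/3$ as $t\to0$, and $r\alpha/(3r+2)$ along sequences in $\ell^{r,\infty}$. These exponents are necessary in every dimension $d\ge2$. For $d\ge3$ we also lower the sufficient exponents $\alpha/2$ of Cowling and $r\alpha/(2r+2)$ of Cho--Ko--Koh--Lee.
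\end{abstract}
\maketitle

\section{Introduction}
For $\alpha>0$, write
\[
U_tf(x)=e^{it(-\Delta)^{\alpha/2}}f(x)=(2\pi)^{-d}\int_{\R^d}e^{i(x\cdot\xi+t|\xi|^\alpha)}\widehat f(\xi)\,d\xi .
\]
Carleson's problem \cite{Carl} asks for which $s$ one has
\begin{equation}\label{conv}
\lim_{t\to0}U_tf=f\quad\text{a.e.}\quad\forall f\in H^s(\R^d).
\end{equation}
For $\alpha=2$ the critical exponent is $d/(2d+2)$. This is due to Carleson \cite{Carl} and Dahlberg--Kenig \cite{DK} when $d=1$, and to Bourgain \cite{B2}, Du--Guth--Li \cite{DGL} and Du--Zhang \cite{DZ} when $d\ge2$. The endpoint has recently been announced in \cite{OA}. The condition $s>d/(2d+2)$ remains sufficient for all $\alpha>1$ \cite{CK}.

Much less is known for $0<\alpha<1$. Walther found the critical exponent $\alpha/4$ for $d=1$ \cite{W1}, and for the global maximal estimate with radial data \cite{W2}. For general data and $d\ge2$, the known conditions are that $s>\alpha/2$ is sufficient (Cowling \cite{Co}) and $s\ge\alpha/4$ is necessary. See \cite{CKKL,JK} for recent accounts.

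\subsection*{Convergence along sequences}
Let $t_n\in(0,1]$ tend to zero. The sequential form of \eqref{conv} is
\begin{equation}\label{seq}
\lim_{n\to\infty}U_{t_n}f=f\quad\text{a.e.}\quad\forall f\in H^s(\R^d).
\end{equation}
Recall that $\{t_n\}\in\ell^{r,\infty}$ means $\#\{n:t_n>\vartheta\}\lesssim\vartheta^{-r}$ for $\vartheta>0$. Dimou and Seeger \cite{DS} characterized \eqref{seq} for decreasing convex sequences when $d=1$. Li, Wang and Yan \cite{LWY} found the critical exponent for the class $\ell^{r,\infty}$ when $\alpha=2$ and $d\ge2$, and they list the case $0<\alpha<1$, $d\ge2$ as open. Cho, Ko, Koh and Lee \cite{CKKL} showed how to pass from maximal estimates over $0<t\le1$ to sequential ones. For $0<\alpha<1$ and $d\ge2$, their theorem gives \eqref{seq} when $\{t_n\}\in\ell^{r,\infty}$ and
\begin{equation}\label{old}
s>\frac{r\alpha}{2r+2}
\end{equation}
(compare also \cite{SS}).

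\subsection*{Maximal estimates}
As usual, \eqref{conv} and \eqref{seq} follow respectively from
\begin{align}
\big\|\sup_{0<t\le1}|U_tf|\big\|_{L^2(\R^d)}&\le C\|f\|_{H^s},\label{max}\\
\big\|\sup_n|U_{t_n}f|\big\|_{L^2(\R^d)}&\le C\|f\|_{H^s}.\label{tnmax}
\end{align}
Our main result improves \eqref{old} in every dimension $d\ge2$.

\begin{thm}\label{main}
There are exponents $s_d\in(0,\frac12)$, $d\ge2$, with $s_2=\frac13$, for which the following holds. Let $0<\alpha<1$ and $0<r<\infty$. Then \eqref{max} holds for $s>\alpha s_d$. If $\{t_n\}\in\ell^{r,\infty}$, then \eqref{tnmax} holds for
\[
s>\frac{r\alpha s_d}{r+2s_d}.
\]
\end{thm}

The next theorem shows that the planar exponents cannot be lowered. A sequence is called convex if $t_n-t_{n+1}$ is nonincreasing.

\begin{thm}\label{nec}
Let $d\ge2$, $0<\alpha<1$ and $0<r<\infty$, and let $\{t_n\}$ be decreasing and convex. If \eqref{seq} holds with $s=r\alpha/(3r+2)$, then $\{t_n\}\in\ell^{r,\infty}$.
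\end{thm}

\begin{coro}\label{plane}
Let $d=2$, $0<\alpha<1$ and $0<r<\infty$.
\begin{enumerate}
\item[(i)] \eqref{conv} holds if $s>\alpha/3$ and fails if $s<\alpha/3$.
\item[(ii)] \eqref{seq} holds for all $\{t_n\}\in\ell^{r,\infty}$ if $s>r\alpha/(3r+2)$, and fails for $t_n=n^{-1/r}$ if $s<r\alpha/(3r+2)$.
\end{enumerate}
The negative assertions hold for every $d\ge2$.
\end{coro}

\begin{rk}
We do not treat the endpoints. For $d\ge3$ we prove only that the critical exponent for \eqref{conv} lies in $[\alpha/3,\alpha s_d]$, and our value of $\frac12-s_d$ is very small. We have not been able to decide whether $\alpha/3$ is critical in all dimensions. The question raised in \cite{CKKL} of sharpness for $\alpha>1$, $\alpha\ne2$, is not addressed here.
\end{rk}

\subsection*{Rescaling along asymptotic curves}
For $0<\alpha<1$ the graph of $|\xi|^\alpha$ is saddle shaped. For the model saddle $\xi_1\xi_2$ the regularity $1/2$ is necessary, because that surface contains lines (Rogers--Vargas--Vega \cite{RVV}). Lines have contact of order at most two with our surface. Their example therefore survives only on segments of length $R^{-1/3}$, where $R$ is the length of the time interval. This leads to Theorem \ref{nec}.

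For the positive result in the plane we use the asymptotic curves, which are logarithmic spirals, as coordinate lines. We decompose the frequencies into $a\times b$ rectangles with $a^2\lesssim b$ and $b^2\lesssim a$. Rescaling such a rectangle with $a\ge b$ produces the factor $(a^2/b)^{1/3}\lesssim1$. When $b\sim a^2$ the rectangle cannot be made thinner. At exactly this point, however, the bending of the asymptotic curve separates the asymptotic directions, and a broad estimate applies.

Several ideas come from earlier work. The broad estimate follows the scheme of Du--Guth--Li \cite{DGL}, with the broad functions of Guth \cite{G1,G2}. Lemma \ref{dec} is a variant of the refined decoupling in \cite{GIOW}. Separation in both asymptotic directions goes back to Lee \cite{L} and Vargas \cite{V}. Related decompositions and decoupling inequalities for negatively curved surfaces appear in \cite{BMV,GMO,DW,GLX}. For $d\ge3$ we use the method of Bourgain--Guth \cite{BG}, in the spirit of \cite{B1}. The additional observation there is that degeneracy occurs only near one sphere, where the solution varies slowly in time.

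\subsubsection*{Organization of the paper}
Sections \ref{sec2} and \ref{sec3} contain the estimates at unit frequency for $d=2$ and for general $d$. The results stated above are deduced in Section \ref{sec4}.

\subsubsection*{Notations}
From now on $0<\alpha<1$, $\phi(\xi)=|\xi|^\alpha$ and $\mathbb A_\lambda=\{\lambda\le|\xi|\le2\lambda\}$. We write $z=(x,t)$, and $(\xi,\sigma)$ for the dual variables. Constants in $\lesssim$ may depend on fixed parameters such as $\alpha,\epsilon,\delta,\nu,A,K$. Constants $C$ in exponents depend only on $d$. For a box or ball $Q$, $\psi_Q$ is a Schwartz function adapted to $Q$, with $|\psi_Q|\ge1$ on $Q$ and Fourier support in the dual of $Q$ centered at the origin.

\section{Temporally localized estimates in the plane}\label{sec2}
Let $\mathcal M$ be the class of Borel measures $\mu$ on $\R^3$ with $\mu(B(z,\rho))\le\rho^2$ for all $z$ and all $\rho\ge1$. If $\widehat F$ is supported in a ball of bounded radius, then
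\begin{equation}\label{lc}
\int|F|^p\,d\mu\lesssim\|F\|_p^p,\qquad 1\le p<\infty,\ \mu\in\mathcal M .
\end{equation}

\begin{prop}\label{planar}
Let $d=2$, $\epsilon>0$, $R\ge1$ and $\mu\in\mathcal M$. If $\supp\widehat f\subset\mathbb A_1$, then
\[
\int_{|t|\le R}|U_tf(x)|^2\,d\mu(x,t)\lesssim R^{\frac23+\epsilon}\|f\|_2^2 .
\]
\end{prop}

We first prove an estimate for separated frequencies. Let $\mathcal H$ be the class of smooth functions $h$ on $B(0,4)\subset\R^2$ with $\|h-\xi_1\xi_2\|_{C^2}\le1/100$ and $|\partial^\beta h|\le C_\beta$. Here $(C_\beta)$ is a fixed family of large constants. For $(w,c)\in\mathbb S^1\times\R$, put
\[
\Delta_{w,c}(\xi)=|\partial_wh(\xi)-c|+|\partial_w^2h(\xi)| .
\]
This vanishes exactly when $(w,c)$ is an asymptotic direction of the graph of $h$ at $\xi$.

\begin{Def}
Sets $\omega_1,\dots,\omega_A\subset B(0,3-\nu)$ are \emph{$\nu$-separated} if, whenever $\xi\in\omega_j$, $\xi'\in\omega_{j'}$ and $j\ne j'$,
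\[
|\xi-\xi'|\ge\nu\quad\text{and}\quad\Delta_{w,c}(\xi)+\Delta_{w,c}(\xi')\ge\nu\quad\forall (w,c)\in\mathbb S^1\times\R .
\]
\end{Def}

The $O(R^{-1/2})$-neighborhoods of $\nu$-separated sets are $\nu/2$-separated for large $R$.

\begin{prop}\label{broad}
For every $\epsilon>0$ there is an integer $A$ with the following property. If $\nu>0$, $h\in\mathcal H$, $\mu\in\mathcal M$, $R\ge1$, and the supports of $\widehat{f_1},\dots,\widehat{f_A}$ are $\nu$-separated, then
\[
\int_{|t|\le R}\min_j|e^{ith(D)}f_j(x)|^2\,d\mu\le C_{\epsilon,\nu}R^{\frac23+\epsilon}\sum_j\|f_j\|_2^2 .
\]
\end{prop}

It is important that $A$ does not depend on $\nu$.

\subsection{Decoupling for coplanar wave packets}
Fix a small $\delta>0$ and let $R$ be large. We use the standard decomposition $f=\sum_Tc_T\varphi_T$, indexed by $(\xi_T,x_T)\in R^{-1/2}\mathbb Z^2\times R^{1/2}\mathbb Z^2$, where
\[
\widehat{\varphi_T}(\xi)=R^{1/2}\chi(R^{1/2}(\xi-\xi_T))e^{-ix_T\cdot\xi}
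\]
for a fixed bump function $\chi$. Only those $\xi_T$ within $O(R^{-1/2})$ of $\supp\widehat f$ occur. We have $\sum|c_T|^2\sim\|f\|_2^2$, and $\|\sum_{\W}c_T\varphi_T\|_2^2\lesssim\sum_{\W}|c_T|^2$ for every subfamily $\W$. Put $u_T=c_Te^{ith(D)}\varphi_T$ and
\[
\Lambda T=\{z:|x-x_T+t\nabla h(\xi_T)|\le\Lambda R^{\frac12+\delta}\},
\]
and identify $T$ with the tube $1T$. For $|t|\lesssim R$, integration by parts gives
\[
|u_T(z)|\le C_N|c_T|R^{-1/2}\big(1+R^{-1/2}|x-x_T+t\nabla h(\xi_T)|\big)^{-N}.
\]
By the Cauchy--Schwarz inequality it follows that, for every $N$,
\begin{equation}\label{tail}
\sum_{T:\,z\notin T}|u_T(z)|\le C_NR^{-N}\Big(\sum_T|c_T|^2\big(1+|x-x_T|/R\big)^{-4}\Big)^{1/2}.
\end{equation}
Terms that are $O(R^{-N})$ for every $N$ will be called negligible.

Given $\nu>0$, call a family of tubes \emph{coplanar} if there is $(w,c)\in\mathbb S^1\times\R$ such that all its members satisfy
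\begin{equation}\label{cop}
|\partial_wh(\xi_T)-c|\le R^{-\frac12+3\delta},\qquad|\partial_w^2h(\xi_T)|\ge\nu/8 .
\end{equation}
Subfamilies of coplanar families are coplanar.

\begin{lem}\label{dec}
There is $\Lambda=\Lambda(\delta)\ge1$ with the following property. Let $\W$ be a family of tubes meeting $B(0,R)$ with $\sum_{\W}|c_T|^2\le1$. Set
\[
u=\sum_{T\in\W}u_T,\qquad m=R^{-7}+\sum_{T\in\W}|c_T|^2\chi_{\Lambda T}.
\]
Let $Y$ be the set of $z\in B(0,R)$ for which $\{T\in\W:z\in\Lambda T\}$ is coplanar. Then, for $\mu\in\mathcal M$,
\[
\int_Y|u|^6m^{-2}\,d\mu\lesssim R^{-1+C\sqrt\delta}.
\]
\end{lem}

\begin{proof}
Choose $J$ with $\sqrt\delta\le2^{-J}<2\sqrt\delta$. Let $\rho_0=8$, and for $1\le i\le J$ let $\rho_i\sim R^{-1/2+2^{-i-1}}$ be dyadic. Then, for $0\le i<J$,
\begin{equation}\label{rho}
\rho_{i+1}^2\sim\rho_iR^{-1/2},\qquad\rho_{i+1}\gtrsim R^{-\frac12+3\delta}.
\end{equation}
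Partition $[-4,4)^2$ into squares $\tau$ of side $\rho_i$, which we call squares of level $i$. Let $\W_\tau=\{T\in\W:\xi_T\in\tau\}$ and $u_\tau=\sum_{\W_\tau}u_T$, and discard $\tau$ if $\W_\tau$ is empty. Put $\Lambda_i=1+2C_0(J-i)$ with $C_0$ a large constant, and let $\Lambda=\Lambda_0$. For $\tau$ of level $i$, define
\begin{align*}
m_\tau&=\sum_{T\in\W_\tau}\big(R^{-10}+|c_T|^2\chi_{\Lambda_iT}\big),\\
Y_\tau&=\big\{z\in B(0,(i+1)R):\{T\in\W_\tau:z\in\Lambda_iT\}\text{ is coplanar}\big\}.
\end{align*}
Set
\[
\mathcal I_i=\sum_{\tau\text{ of level }i}\int_{Y_\tau}|u_\tau|^6m_\tau^{-2}\,d\mu_i,
\]
where $\mu_0=\mu$ and $\mu_i$ is Lebesgue measure for $i\ge1$. Since $\#\W\lesssim R^2$, the integral in the lemma is at most $\mathcal I_0$. We claim that
\begin{equation}\label{step}
\mathcal I_i\lesssim R^{C\delta}\mathcal I_{i+1}+R^{-100},\qquad0\le i<J .
\end{equation}

Fix $\tau$ of level $i$ and a point $\xi_\tau\in\tau\cap B(0,3)$. Tile $\R^3$ by translates $Q$ of the box
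\[
\{z:|x+t\nabla h(\xi_\tau)|_\infty\le R^{1/2},\ |t|\le R^{1/2}/\rho_i\},
\]
and let $\widetilde Q$ be the concentric $R^\delta$-dilate of $Q$. For $T\in\W_\tau$, the vector $x+t\nabla h(\xi_T)$ varies by at most $C_0R^{1/2+\delta}$ on $\widetilde Q$. Suppose that $Q$ contains a point $z_Q\in Y_\tau$, and let
\[
\W_Q=\{T\in\W_\tau:z_Q\in(\Lambda_i-C_0)T\}.
\]
This family is coplanar. For all $z,z'\in\widetilde Q$ we have
\begin{equation}\label{nest}
\{T\in\W_\tau:z'\in\Lambda_{i+1}T\}\subset\W_Q\subset\{T\in\W_\tau:z\in\Lambda_iT\}.
\end{equation}
For each square $\tau'\subset\tau$ of level $i+1$, put
\[
v_{\tau'}=\sum_{T\in\W_{\tau'}\cap\W_Q}u_T,\qquad
n_{\tau'}=R^{-10}\#\W_{\tau'}+\sum_{T\in\W_{\tau'}\cap\W_Q}|c_T|^2 .
\]
By \eqref{nest}, $\widetilde Q\subset Y_{\tau'}$, and on $\widetilde Q$ we have $n_{\tau'}\ge m_{\tau'}$ and $\sum_{\tau'}n_{\tau'}\le m_\tau$. By \eqref{tail}, $u_{\tau'}-v_{\tau'}$ is negligible on $\widetilde Q$. We next show that
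\begin{equation}\label{l2}
\Big\|\sum_{\tau'}\psi_Qv_{\tau'}\Big\|_6\lesssim R^\delta\Big(\sum_{\tau'}\|\psi_Qv_{\tau'}\|_6^2\Big)^{1/2}.
\end{equation}

Take $(w,c)$ as in \eqref{cop} for $\W_Q$. Write $\xi=\eta w^\perp+\zeta w$ and $\Phi(\eta,\zeta)=h(\xi)-c\zeta$. After splitting the $\tau'$ into $O_\nu(1)$ groups, we may assume that they lie in a disc of radius much smaller than $\nu^2$. By \eqref{cop} and the implicit function theorem, there is a smooth function $\zeta_*$ with $\Phi_\zeta(\eta,\zeta_*(\eta))=0$ such that the relevant $\xi_T$ lie within $O(R^{-1/2+3\delta})$ of its graph. The function $\Psi(\eta)=\Phi(\eta,\zeta_*(\eta))$ has bounded derivatives, and
\[
|\Psi''|=|\det\nabla^2h|/|\Phi_{\zeta\zeta}|\sim1 .
\]
On the Fourier support of $\psi_Qu_T$ we have $|\xi-\xi_T|\lesssim R^{-1/2}$ and $|\sigma-h(\xi)|\lesssim\rho_iR^{-1/2}$. Taylor expansion in $\zeta$ and \eqref{rho} therefore give
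\[
|\sigma-c\zeta-\Psi(\eta)|\lesssim\rho_iR^{-1/2}+R^{-1+6\delta}\lesssim\rho_{i+1}^2
\]
there. On the Fourier support of $\psi_Qv_{\tau'}$, the variable $\eta$ lies in an interval of length $O(\rho_{i+1})$. These intervals overlap boundedly, because the squares $\tau'$ that occur lie within $O(\rho_{i+1})$ of the graph of $\zeta_*$.

The theorem of Bourgain--Demeter \cite{BD} states that $\|\sum F_I\|_6\le C_\epsilon\rho^{-\epsilon}(\sum\|F_I\|_6^2)^{1/2}$ when the $\widehat{F_I}$ are supported in the $O(\rho^2)$-neighborhood of the graph of such a $\Psi$, over boundedly overlapping intervals $I$ of length $O(\rho)$. We apply it in the variables $(\eta,\sigma-c\zeta)$ and use Minkowski's inequality in the remaining variable. This proves \eqref{l2}.

By H\"older's inequality, $(\sum a_{\tau'}^2)^3\le(\sum n_{\tau'})^2\sum a_{\tau'}^6n_{\tau'}^{-2}$ for any $a_{\tau'}\ge0$. Together with \eqref{lc} and \eqref{l2}, this gives, up to negligible terms,
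\[
\int_Q|u_\tau|^6m_\tau^{-2}\,d\mu_i\lesssim R^{6\delta}\sum_{\tau'}n_{\tau'}^{-2}\|\psi_Qv_{\tau'}\|_6^6\lesssim R^{6\delta}\sum_{\tau'}\int_{\widetilde Q}|u_{\tau'}|^6m_{\tau'}^{-2}\,dz .
\]
The errors remain negligible since all the weights are at least $R^{-10}$. The boxes $\widetilde Q$ overlap $O(R^{3\delta})$ times, so summation over $Q$ and $\tau$ proves \eqref{step}.

If $\tau$ has level $J$, each point lies in $O(R^{C\sqrt\delta})$ tubes of $\W_\tau$, and $m_\tau\ge|c_T|^2$ on $T$. Also $\|u_T(\cdot,t)\|_6^6\lesssim R^{-2}|c_T|^6$ by Bernstein's inequality. Hence
\[
\mathcal I_J\lesssim R^{C\sqrt\delta}\sum_{c_T\ne0}|c_T|^{-4}\int_{|t|\lesssim R}|u_T|^6\,dz+R^{-100}\lesssim R^{-1+C\sqrt\delta}.
\]
Since $J\delta\le\sqrt\delta$, the lemma follows by iterating \eqref{step}.
\end{proof}

\subsection{Proof of Proposition \ref{broad}}
We use two results of Guth.
\begin{enumerate}
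\item[(P1)] \cite[Corollary 1.7]{G1} Given $0\le G\in L^1(\R^3)$ and $D\ge1$, there is a product $P$ of nonsingular polynomials, with $\deg P\le D$, such that $\int_OG\lesssim D^{-3}\int G$ for every component $O$ of $\R^3\setminus Z(P)$. Here $Z(P)$ is the zero set of $P$.
\item[(P2)] \cite[Lemma 5.7]{G2} Let $P'$ be nonsingular with $\deg P'\le D$, and consider a cylinder of radius $\rho$. The points of $Z(P')$ in the cylinder at which the tangent plane makes an angle greater than $\theta$ with the axis can be covered by $O(D^3)$ balls of radius $O(\rho/\theta)$.
\end{enumerate}

Write $u_j=e^{ith(D)}f_j$. Let $M_{A,\nu}(R)$ be the least constant such that
\[
\int_B\min_{j\le A}|u_j|^3\,d\mu\le M_{A,\nu}(R)\Big(\sum_j\|f_j\|_2^2\Big)^{3/2}
\]
for all balls $B$ of radius $R$ and all $h,\mu,f_j$ as in the proposition. Clearly $M_{A,\nu}(R)\lesssim R^2$, and $M_{A,\nu}$ is nonincreasing in $A$. We claim that, for $A\ge3$ and large $R$,
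\begin{equation}\label{rec}
M_{A,\nu}(R)\lesssim M_{A,\nu/2}(R^{1-\delta^2})+R^{6\delta^2}M_{A-2,\nu/2}(R^{1-\delta})+R^{C\sqrt\delta}.
\end{equation}

By translation, assume $B=B(0,R)$. Decompose each $f_j$ into wave packets, normalized so that the squares of all the coefficients sum to $1$. By \eqref{tail} we may keep only the tubes that meet $B$. Let $\mathcal I=\int_B\min_j|u_j|^3d\mu$ and $D=R^{\delta^2}$. Apply (P1) to the convolution of $\chi_B\min_j|u_j|^3\mu$ with a probability density supported in the unit ball. Let $\mathcal N$ be the $2R^{1/2+\delta}$-neighborhood of $Z(P)$.

\emph{The contribution of $B\setminus\mathcal N$.} Divide this set into pieces $O'$, according to the components of $\R^3\setminus Z(P)$ and a grid of cubes of side $R/D$. The contribution $\mathcal I_{O'}$ of a piece is $O(D^{-3}\mathcal I)$. If a tube meets $O'$, then its axis passes through the same component within the same or a neighboring cube. So each tube meets $O(D)$ pieces. Let $e_{O'}$ be the sum of $|c_T|^2$ over all $j$ and all tubes meeting $O'$. Then $\sum e_{O'}\lesssim D$. Up to negligible terms, $\mathcal I_{O'}\lesssim M_{A,\nu/2}(R/D)e_{O'}^{3/2}$. Writing $\mathcal I_{O'}=\mathcal I_{O'}^{1/3}\mathcal I_{O'}^{2/3}$, we obtain
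\begin{equation}\label{cell}
\sum_{O'}\mathcal I_{O'}\lesssim\mathcal I^{1/3}\big(M_{A,\nu/2}(R/D)+1\big)^{2/3}.
\end{equation}

\emph{The contribution of $B\cap\mathcal N$.} Cover $B$ by $O(R^{3\delta})$ boundedly overlapping balls $B_k$ of radius $R^{1-\delta}$. Call $T$ \emph{transverse} to $B_k$ if, for some nonsingular factor $P'$ of $P$, there is a point of $Z(P')\cap2B_k$ within $(\Lambda+2)R^{1/2+\delta}$ of the axis of $T$ at which the tangent plane makes an angle greater than $R^{-1/2+2\delta}$ with that axis. Otherwise call $T$ \emph{tangent} to $B_k$. Split $u_j=u_{j,k}^{\rm tr}+u_{j,k}^{\rm ta}$ accordingly. At any point, either three indices satisfy $|u_{j,k}^{\rm ta}|\ge|u_j|/2$, or $A-2$ indices satisfy $|u_{j,k}^{\rm tr}|\ge|u_j|/2$. Thus
\[
\min_j|u_j|\le2\max_{\#S=A-2}\min_{j\in S}|u_{j,k}^{\rm tr}|+2\max_{\#S=3}\min_{j\in S}|u_{j,k}^{\rm ta}| .
\]
By (P2), each tube is transverse to $O(D^4)$ of the balls. The first term therefore contributes $O(D^6M_{A-2,\nu/2}(R^{1-\delta}))$ in total.

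For the second term, fix $k$. Let $Y_j$ and $m_j$ be given by Lemma \ref{dec} for $u_{j,k}^{\rm ta}$. Given $z\in B\cap B_k\cap\mathcal N$, choose a point of $Z(P)$ within $2R^{1/2+\delta}$ of $z$, and a factor of $P$ vanishing there. Every tangent tube with $z\in\Lambda T$ makes an angle at most $R^{-1/2+2\delta}$ with the corresponding tangent plane. If there is such a tube, the normal to this plane can be written as $(w,c)$ with $|w|=1$, and all these tubes satisfy the first inequality in \eqref{cop}. By separation, there is at most one $j$ having a tube with $\Delta_{w,c}(\xi_T)<\nu/4$. Hence $z\in Y_j$ for all but at most one $j$.

It now suffices to integrate $|u_{j,k}^{\rm ta}u_{j',k}^{\rm ta}|^{3/2}$ over $Y_j\cap Y_{j'}$ for $j\ne j'$. If $T$ and $T'$ come from $f_j$ and $f_{j'}$, then $\Lambda T\cap\Lambda T'$ has diameter $O(R^{1/2+\delta})$. So $\int_Bm_jm_{j'}\,d\mu\lesssim R^{1+2\delta}$. H\"older's inequality and Lemma \ref{dec} give
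\begin{align*}
\int_{Y_j\cap Y_{j'}}|u_{j,k}^{\rm ta}u_{j',k}^{\rm ta}|^{\frac32}d\mu
&\le\prod_{l=j,j'}\Big(\int_{Y_l}|u_{l,k}^{\rm ta}|^6m_l^{-2}d\mu\Big)^{\frac14}\Big(\int_Bm_jm_{j'}\,d\mu\Big)^{\frac12}\\
&\lesssim R^{C\sqrt\delta}.
\end{align*}
Summing over $k$ and combining with \eqref{cell} proves \eqref{rec}.

Define
\[
\gamma_A=\sup_{\nu>0}\limsup_{R\to\infty}\frac{\log(1+M_{A,\nu}(R))}{\log R}\in[0,2].
\]
This sequence decreases to a limit $\gamma$. By \eqref{rec},
\[
\gamma_A\le\max\big\{(1-\delta^2)\gamma_A,\ (1-\delta)\gamma_{A-2}+6\delta^2,\ C\sqrt\delta\big\}.
\]
Letting $A\to\infty$ gives $\gamma\le\max\{6\delta,C\sqrt\delta\}$ for every small $\delta$. So $\gamma=0$.

Choose $A$ with $\gamma_A<\epsilon$. On a ball of radius $2R$, the proposition follows from H\"older's inequality, since such a ball has measure at most $4R^2$. To finish, cover the slab $|t|\le R$ by boundedly overlapping balls of this radius. In each ball, keep only the wave packets whose tubes meet it. Each tube meets $O(1)$ of the balls, and the square of the right side of \eqref{tail} has $\mu$-integral $O(R^{2-2N}\|f\|_2^2)$ over the slab. Summation over the balls proves the proposition for large $R$. For bounded $R$ it follows from \eqref{lc}.\qed

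\subsection{Rescaling}
Identify $\R^2$ with $\mathbb C$ and put $\kappa=\sqrt{1-\alpha}$. We parametrize the graph of $\phi$ by
\[
X(p,q)=\big(e^{(1+i\kappa)p+(1-i\kappa)q},\ e^{\alpha(p+q)}\big).
\]
Let $\beta_\pm=\frac\alpha2\pm1$, and note that $\beta_-\neq0$. Direct computation gives
\begin{gather}
X_{pp}=\beta_+X_p+\beta_-X_q,\qquad X_{qq}=\beta_-X_p+\beta_+X_q,\label{pde}\\
V:=X_{pq}+\beta_-(X_p+X_q)=2\alpha(\alpha-1)e^{\alpha(p+q)}e_3 .\notag
\end{gather}
In particular $X_p,X_q,V$ are linearly independent. We work in a fixed bounded region of the $(p,q)$-plane.

Let $K$ be a large integer. A $K$-adic rectangle $\tau=[p_0,p_0+a)\times[q_0,q_0+b)$, with $a=K^{-i}$ and $b=K^{-j}$, is \emph{admissible} if
\[
i,j\ge2,\qquad j\le2i-1,\qquad i\le2j-1 .
\]
Then $a$, $b$, $a^2/b$ and $b^2/a$ are all at most $1/K$. Divide $\tau$ into \emph{columns} of size $a/K\times b$, into \emph{rows} of size $a\times b/K$, and into \emph{cells} of size $a/K\times b/K$. The cells are always admissible. If the rows are not admissible, then $a^2/b=1/K$ and the columns are admissible. The symmetric statement also holds. Two cells are \emph{linked} if they lie in equal or neighboring admissible columns, or in equal or neighboring admissible rows.

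Let $L_\tau$ be the matrix with columns $aX_p,bX_q,abV$, evaluated at $(p_0,q_0)$. Set
\[
\Gamma(y)=L_\tau^{-1}\big(X(p_0+ay_1,q_0+by_2)-X(p_0,q_0)\big).
\]

\begin{lem}\label{geo}
Let $K$ be sufficiently large and let $\tau$ be admissible. Then $\Gamma([0,1]^2)$ is contained in the graph over $B(0,2)$ of a function $h\in\mathcal H$. Pairwise unlinked cells of $\tau$ correspond to $\nu$-separated subsets of $B(0,2)$, where $\nu>0$ depends only on $K$ and $\alpha$.
\end{lem}

\begin{proof}
We denote derivatives in $y$ by subscripts. By \eqref{pde},
\begin{equation}\label{pde2}
\Gamma_{11}=a\beta_+\Gamma_1+\frac{a^2}b\beta_-\Gamma_2,\qquad\Gamma_{22}=\frac{b^2}a\beta_-\Gamma_1+b\beta_+\Gamma_2 .
\end{equation}
At the origin, $\Gamma=0$, $\Gamma_1=e_1$, $\Gamma_2=e_2$ and $\Gamma_{12}=e_3+O(1/K)$. Differentiating \eqref{pde2}, we see that the frame $(\Gamma_1,\Gamma_2,\Gamma_{12})$ solves a first order linear system with constant coefficients. These coefficients are within $O(1/K)$ of the ones for $(y_1,y_2,y_1y_2)$. Hence $\Gamma=(y_1,y_2,y_1y_2)+O(1/K)$ in $C^3([-10,10]^2)$, and all derivatives of $\Gamma$ are bounded independently of $K$ and $\tau$. This proves the first assertion.

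By \eqref{pde2}, the asymptotic directions of the surface are $\Gamma_1$ and $\Gamma_2$. Let $G(y)\in\R^2$ be defined by requiring that $\Gamma_1(y)$ be parallel to $(1,G(y))$. The term $a\beta_+\Gamma_1$ does not change the direction of $\Gamma_1$, so
\[
\partial_1G=\frac{a^2}b\beta_-\big((1,y_1)+O(1/K)\big),\qquad\partial_2G=(0,1)+O(1/K).
\]
Integrate along the segment joining $y,y'\in[0,1]^2$, and argue symmetrically for $\Gamma_2$. We obtain the following bounds for the angles between lines:
\begin{align*}
\angle(\Gamma_1(y),\Gamma_1(y'))&\gtrsim\tfrac{a^2}b|y_1-y_1'|+|y_2-y_2'|,\\
\angle(\Gamma_2(y),\Gamma_2(y'))&\gtrsim|y_1-y_1'|+\tfrac{b^2}a|y_2-y_2'| .
\end{align*}
Also $\angle(\Gamma_1(y),\Gamma_2(y'))\gtrsim1$.

Suppose $y$ and $y'$ come from unlinked cells. If rows and columns are both admissible, then $|y_1-y_1'|$ and $|y_2-y_2'|$ are both at least $1/K$. If the rows are not admissible, then $|y_1-y_1'|\ge1/K$ and $a^2/b=1/K$. The remaining case is symmetric. In every case $|y-y'|\ge1/K$ and all the angles above are $\gtrsim K^{-2}$. Finally, $\nabla^2h$ is uniformly nondegenerate and indefinite, so $(w,c)$ makes an angle $O(\Delta_{w,c}(\xi))$ with an asymptotic direction at $\xi$. Thus $\Delta_{w,c}(\xi)+\Delta_{w,c}(\xi')\gtrsim K^{-2}$ at the points $\xi,\xi'$ corresponding to $y,y'$.
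\end{proof}

\subsection{Proof of Proposition \ref{planar}}
Given $\epsilon$, take $A$ from Proposition \ref{broad}. Then take $K$ so large that Lemma \ref{geo} applies and $30A^2\le K^\epsilon$. By \eqref{lc} we may assume $R\ge K^4$. Write
\[
U_tf(x)=\int e^{iz\cdot X(p,q)}g(p,q)\,dp\,dq,
\]
where $g$ is supported in a fixed bounded set and $\|g\|_2\sim\|f\|_2$. Let $u_\tau$ be the same integral taken over $\tau$. For admissible $\tau$, put $\mathcal B_\tau=\max\min_j|u_{\omega_j}|$, where the maximum is over all $A$-tuples of pairwise unlinked cells $\omega_j$ of $\tau$. We claim that
\begin{equation}\label{bn}
|u_\tau(z)|\le2K^2\mathcal B_\tau(z)+30A^2\max_{\tau'}|u_{\tau'}(z)|,
\end{equation}
where $\tau'$ ranges over the admissible rows, columns and cells of $\tau$.

Call a cell $\omega$ significant if $|u_\omega(z)|\ge|u_\tau(z)|/(2K^2)$. If there are $A$ pairwise unlinked significant cells, then \eqref{bn} holds. Otherwise, a maximal unlinked family shows that the significant cells are covered by at most $3A$ admissible columns and $3A$ admissible rows. The cells outside their union contribute at most $|u_\tau(z)|/2$. By inclusion and exclusion, the integral over the union is a signed sum of at most $6A+9A^2$ terms $u_{\tau'}(z)$. This proves \eqref{bn}.

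Start from the $O(1)$ squares of side $K^{-2}$, and iterate \eqref{bn} until $ab\le1/R$. This takes at most $\log R/\log K$ steps. Therefore
\begin{equation}\label{sumtau}
|U_tf(x)|^2\lesssim R^{2\epsilon}\Big(\sum_{ab>1/R}\mathcal B_\tau(z)^2+\sum_{K^{-2}/R\le ab\le1/R}|u_\tau(z)|^2\Big),
\end{equation}
where both sums are over admissible rectangles.

Fix $\tau$ and suppose, by symmetry, that $a\ge b$. Put $(\tilde x,\tilde t)=L_\tau^{\mathsf T}z$. Since $V$ is parallel to $e_3$, we have $|\tilde t|\sim ab|t|$. For $\omega\subset\tau$, a change of variables gives
\[
|u_\omega(z)|=(ab)^{1/2}|e^{i\tilde th(D)}f_\omega(\tilde x)|,\qquad\|f_\omega\|_2\sim\|g\|_{L^2(\omega)},
\]
with $\widehat{f_\omega}$ supported in the set corresponding to $\omega$. The preimage under $L_\tau^{\mathsf T}$ of a ball of radius $\rho\ge1$ lies in a box with sides comparable to $\rho/a$, $\rho/b$ and $\rho/(ab)$. This box is covered by $O(a/b^2)$ balls of radius $\rho/a$. Hence the image of $\mu$ under $L_\tau^{\mathsf T}$ is $C(ab^2)^{-1}$ times a measure in $\mathcal M$.

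Suppose $ab>1/R$. By Lemma \ref{geo} and Proposition \ref{broad}, summed over the $O(1)$ tuples of cells,
\[
\int_{|t|\le R}\mathcal B_\tau^2\,d\mu\lesssim\frac{ab}{ab^2}(abR)^{\frac23+\epsilon}\|g\|_{L^2(\tau)}^2\le\Big(\frac{a^2}b\Big)^{\frac13}R^{\frac23+\epsilon}\|g\|_{L^2(\tau)}^2 .
\]
If $ab\sim1/R$, then $|\tilde t|\lesssim1$, and \eqref{lc} gives the same bound for $\int_{|t|\le R}|u_\tau|^2d\mu$. We have $a^2/b\le1$, the rectangles of a given shape are disjoint, and there are $O(\log^2R)$ shapes. So \eqref{sumtau} yields the bound $R^{2/3+4\epsilon}\|f\|_2^2$. As $\epsilon$ is arbitrary, the proof is complete.\qed

\section{Temporally localized estimates in higher dimensions}\label{sec3}
For an affine subspace $\Pi\subset\R^d$ and $H,R\ge1$, let
\[
\Sigma_H(\Pi,R)=\Big\{(\xi,\sigma):\tfrac1H\le|\xi|\le H,\ |\sigma-\phi(\xi)|\le\tfrac HR,\ \dist(\nabla\phi(\xi),\Pi)\le\tfrac HR\Big\}.
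\]

\begin{prop}\label{high}
For $0\le k\le d$ there is $\eta_k>0$, depending only on $k$ and $d$, such that
\[
\|F\|_{L^2_xL^\infty_t(\R^{d+1})}\le C_HR^{-\eta_k}\|F\|_{L^2(\R^{d+1})}
\]
whenever $\dim\Pi=k$ and $\supp\widehat F\subset\Sigma_H(\Pi,R)$.
\end{prop}

We need the multilinear restriction theorem of Bennett--Carbery--Tao \cite{BCT} in the following form. Let $S_0,\dots,S_k\subset\R^{k+1}$ be graphs of bounded size and bounded $C^2$ norm, with the normals of $S_i$ close to the $i$th coordinate direction. If $\widehat{G_i}$ is supported in the $1/R$-neighborhood of $S_i$, then
\begin{equation}\label{bct}
\Big\|\prod_{i=0}^kG_i\Big\|_{L^{2/k}(B)}\le C_\epsilon R^{\epsilon-\frac{k+1}2}\prod_{i=0}^k\|G_i\|_2
\end{equation}
for every ball $B$ of radius $R$. We also use Bernstein's inequality in $t$: if $\sigma$ stays in an interval of length $\ell$ on $\supp\widehat F$, then
\begin{equation}\label{bern}
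\|F\|_{L^2_xL^\infty_t}\lesssim\ell^{1/2}\|F\|_2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{high}]
We argue by induction on $k$. The map $\nabla\phi$ is bi-Lipschitz on annuli, so \eqref{bern} gives $\eta_0=1/2$. Let $k\ge1$. We may assume that $R$ is large and $\|F\|_2=1$. Put $L=R^\beta$, where $\beta>0$ is small and depends only on $d$. After a rotation, write $\xi=(\xi',\xi'')\in\R^k\times\R^{d-k}$ and $\Pi=\R^k\times\{v''\}$, with $|v''|\lesssim1$. If $k=d$, the double-primed variables are absent and the first step below is omitted.

\emph{Step 1. Removing the degenerate frequencies.} The eigenvalues of the matrix $(\alpha|\xi|^{\alpha-2})^{-1}\partial^2_{\xi''}\phi$ are equal to $1$, except possibly for $1-(2-\alpha)|\xi''|^2/|\xi|^2$. On $\supp\widehat F$ we have $\alpha|\xi|^{\alpha-2}\xi''=v''+O(1/R)$. So this eigenvalue equals
\[
1-c_*|\xi|^{2-2\alpha}+O(1/R),\qquad c_*=(2-\alpha)|v''|^2/\alpha^2 .
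\]
Since $\alpha\neq1$, the condition $|1-c_*|\xi|^{2-2\alpha}|\le2/L$ confines $|\xi|$, and hence $\sigma$, to an interval of length $O(1/L)$. By \eqref{bern}, this part of $F$ contributes $O(L^{-1/2})$. We may therefore assume that
\begin{equation}\label{nd}
\|(\partial^2_{\xi''}\phi)^{-1}\|\lesssim L\quad\text{on }\supp\widehat F .
\end{equation}

\emph{Step 2. Narrow cubes.} Fix a measurable function $t(x)$, and define $\mu$ by $\int G\,d\mu=\int G(x,t(x))\,dx$. We must estimate $\int|F|^2d\mu$. Write $F=\sum F_\tau$, where $\tau$ runs over cubes of side $1/L$ in the $\xi$ variable. For each $\tau$ with $F_\tau\ne0$, choose $v_\tau\in\Pi$ with $|\nabla\phi-v_\tau|\lesssim1/L$ on $\tau$.

Tile $\R^{d+1}$ by cubes $Q$ of side $L$, so that $\mu(Q)\le L^d$. Put $a_\tau=\sup_Q|F_\tau|$, and call $\tau$ significant for $Q$ if $a_\tau\ge L^{-2d}\max_{\tau'}a_{\tau'}$. Call $Q$ \emph{narrow} if all significant $v_\tau$ lie within $C_1/L$ of some $(k-1)$-dimensional affine subspace $\Pi'\subset\Pi$. Here $C_1$ is a large constant.

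Let $Q$ be narrow. The insignificant terms sum to $O(L^{-d}\max a_\tau)$ on $Q$, and $a_\tau\lesssim\|\psi_QF_\tau\|_2$. The sum of the significant terms, multiplied by $\psi_Q$, has Fourier support in $\Sigma_{H'}(\Pi',L)$ for some constant $H'$. The induction hypothesis and orthogonality give
\[
\int_Q|F|^2d\mu\lesssim(L^{-d}+L^{-2\eta_{k-1}})\sum_\tau\|\psi_QF_\tau\|_2^2 .
\]
So the narrow cubes contribute $O(L^{-d}+L^{-2\eta_{k-1}})$ in total.

\emph{Step 3. The remaining cubes.} If $Q$ is not narrow, choose significant $\tau_0,\dots,\tau_k$ for which the simplex with vertices $v_{\tau_i}$ has maximal volume. All its heights are at least $C_1/L$, since otherwise $Q$ would be narrow. Moreover,
\[
\sup_Q|F|\lesssim L^{3d}\prod_ia_{\tau_i}^{1/(k+1)}.
\]
Subdivide each $\tau_i$ into cubes of side $L^{-C_2}$, with $C_2=C_2(d)$ large. There are $O(L^C)$ tuples $(F_0,\dots,F_k)$ of the resulting pieces. For each of them we shall show that
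\begin{equation}\label{goal}
\sum_Q\mu(Q)\prod_i\sup_Q|F_i|^{\frac2{k+1}}\lesssim L^CR^{-\frac1{k+1}}.
\end{equation}

Let $W=\sum_Q\mu(Q)|Q|^{-1}\chi_Q$. Then $0\le W\le1$, and $\int_BW\lesssim R^d$ for every ball $B$ of radius $R$. Since $F_i$ has bounded Fourier support, the standard inequality
\[
|F_i|^q\lesssim|F_i|^q*(1+|\cdot|)^{-d-2}
\]
holds for every $q>0$. At the cost of a factor $L^C$, it therefore suffices to bound $\int\prod|F_i|^{2/(k+1)}W\,dz$, uniformly over translates of the $F_i$.

Fix a ball $B$ of radius $R$. By \eqref{nd} and the implicit function theorem, the equation $\partial_{\xi''}\phi=v''$ defines a graph $\xi''=g_i(\xi')$ near the frequencies of $F_i$. Put
\[
\Psi_i(\xi')=\phi(\xi',g_i(\xi'))-v''\cdot g_i(\xi').
\]
Then $\nabla\Psi_i=\partial_{\xi'}\phi(\xi',g_i(\xi'))$ lies within $O(1/L)$ of the first $k$ coordinates of $v_{\tau_i}$, and $|\nabla^2\Psi_i|\lesssim L$. On the Fourier support of $\psi_BF_i$,
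\begin{equation}\label{slice}
|\xi''-g_i(\xi')|\lesssim L/R,\qquad|\sigma-v''\cdot\xi''-\Psi_i(\xi')|\lesssim1/R .
\end{equation}
Define $G_i^y(x',t)=(\psi_BF_i)(x',y-tv'',t)$ for $y\in\R^{d-k}$. By \eqref{slice}, $\widehat{G_i^y}$ is supported in the $O(1/R)$-neighborhood of the graph of $\Psi_i$. The first bound in \eqref{slice}, with Plancherel's theorem and the Cauchy--Schwarz inequality in $\xi''$, also gives
\[
\|G_i^y\|_2^2\lesssim(L/R)^{d-k}\|\psi_BF_i\|_2^2 .
\]

If $C_1$ is large, the bound on the heights shows that the matrix with columns $(-\nabla\Psi_i,1)$ has an inverse of norm $O(L)$. If $C_2$ is large, a linear change of variables with norm and inverse norm $O(L^C)$ thus puts the graphs of the $\Psi_i$ in the form required for \eqref{bct}. So \eqref{bct} applies to the $G_i^y$ with a loss of $L^C$, into which we absorb $R^\epsilon$. Integrating over $y$ in a ball of radius $O(R)$, we get
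\[
\Big(\int_B\prod_i|F_i|^{\frac2k}\Big)^{\frac k{k+1}}\lesssim L^CR^{-1-\frac{d-k}{k+1}}\prod_i\|\psi_BF_i\|_2^{\frac2{k+1}}.
\]
Since $\|W\|_{L^{k+1}(B)}\lesssim R^{d/(k+1)}$, H\"older's inequality gives
\[
\int_B\prod_i|F_i|^{\frac2{k+1}}W\lesssim L^CR^{-\frac1{k+1}}\sum_i\|\psi_BF_i\|_2^2 .
\]
Summing over a boundedly overlapping cover of $\R^{d+1}$ by such balls proves \eqref{goal}.

If $\beta$ is small enough, the cubes that are not narrow therefore contribute $O(L^{-1})$. The proposition follows with $\eta_k=\beta\min\{\eta_{k-1},1/2\}$.
\end{proof}

\section{Maximal estimates for sequential Schr\"odinger means}\label{sec4}

\subsection{Proof of Theorem \ref{main}}
Put $s_2=\frac13$, and $s_d=\frac12-\eta_d$ for $d\ge3$. For every $s_*>s_d$ we have
\begin{equation}\label{unit}
\big\|\sup_{0\le t\le R}|U_tf|\big\|_{L^2(\R^d)}\lesssim R^{s_*}\|f\|_2,\qquad R\ge1,\ \supp\widehat f\subset\mathbb A_1 .
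\end{equation}
When $d=2$, this follows from Proposition \ref{planar}. Indeed, for any measurable $t(x)$, the image of Lebesgue measure under $x\mapsto(x,t(x))$ is $\pi$ times a measure in $\mathcal M$. When $d\ge3$, apply Proposition \ref{high} with $\Pi=\R^d$ to $F=\psi_{[0,R]}(t)U_tf(x)$, for which $\|F\|_2\sim R^{1/2}\|f\|_2$.

The rest is the splitting argument of \cite{DS,CKKL}. Let $\supp\widehat f\subset\mathbb A_\lambda$ with $\lambda\ge1$. Rescaling \eqref{unit} gives
\[
\big\|\sup_{0\le t\le\vartheta}|U_tf|\big\|_2\lesssim(\lambda^\alpha\vartheta)^{s_*}\|f\|_2,\qquad\vartheta\ge\lambda^{-\alpha}.
\]
The choice $\vartheta=1$ gives the bound $\lambda^{\alpha s_*}$ for the supremum over $[0,1]$. If $\{t_n\}\in\ell^{r,\infty}$, we estimate the $O(\vartheta^{-r})$ times $t_n>\vartheta$ by Plancherel's theorem. Taking $\vartheta=\lambda^{-2\alpha s_*/(r+2s_*)}$, we obtain
\[
\big\|\sup_n|U_{t_n}f|\big\|_2\lesssim\big(\vartheta^{-r/2}+(\lambda^\alpha\vartheta)^{s_*}\big)\|f\|_2\lesssim\lambda^{\frac{r\alpha s_*}{r+2s_*}}\|f\|_2 .
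\]
Frequencies $|\xi|\le1$ are handled by the Sobolev embedding in $t$. Choosing $s_*$ close to $s_d$ and summing over dyadic $\lambda$ proves \eqref{max} and \eqref{tnmax}.\qed

\subsection{Proof of Theorem \ref{nec}}
We follow the strategy of \cite{DS}, with a different test function. Let $s=r\alpha/(3r+2)$ and $\mathfrak Mf=\sup_n|U_{t_n}f|$. Suppose that $\{t_n\}\notin\ell^{r,\infty}$. Then there is a sequence of indices $n$ along which
\[
n^{1/r}t_n=\max_{k\le n}k^{1/r}t_k\to\infty .
\]
For such $n$ and all $k\ge n$, convexity gives
\[
t_k-t_{k+1}\le t_{\lceil n/2\rceil}/\lfloor n/2\rfloor\lesssim t_n/n .
\]
Since $t_k\to0$, for any fixed $C_1$ the interval $[0,t_n]$ contains $\gtrsim n$ terms of the sequence that are $C_1t_n/n$-separated.

Choose a unit vector $\xi^0$ with $\xi^0_1=(2-\alpha)^{-1/2}$. This is possible because $d\ge2$ and $\alpha<1$. Then $\partial_1^2\phi(\xi^0)=0$, and $v=\nabla\phi(\xi^0)$ has $v_1\ne0$. Put $R=n^{3/2}$ and $\lambda=(R/t_n)^{1/\alpha}$. For a small constant $c>0$, let
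\[
\theta=\xi^0+\{\eta:|\eta_1|\le cR^{-1/3},\ |\eta_j|\le cR^{-2/3}\text{ for }j\ge2\}.
\]
By Taylor's formula, $\phi(\xi)=\phi(\xi^0)+v\cdot(\xi-\xi^0)+O(c/R)$ on $\theta$. Define $f$ by $\widehat f=2(2\pi)^d|\lambda\theta|^{-1}\chi_{\lambda\theta}$. For $0\le t\le t_n$ we then have $|U_tf|\ge1$ on the box
\[
E_t=\{x:|\lambda x_1+\lambda^\alpha tv_1|\le R^{1/3},\ |\lambda x_j+\lambda^\alpha tv_j|\le R^{2/3}\text{ for }j\ge2\}.
\]
These boxes have measure $\sim|\lambda\theta|^{-1}$. They lie in $B(0,CR/\lambda)$, which is contained in $B(0,1)$ for large $n$. They are disjoint for times separated by $C_1\lambda^{-\alpha}R^{1/3}=C_1t_n/n$, with $C_1$ large. So $\mathfrak Mf\ge1$ on a set $E\subset B(0,1)$ with $|E|\gtrsim n|\lambda\theta|^{-1}$. Therefore
\begin{equation}\label{ratio}
\frac{\|f\|_{H^s}^2}{|E|}\lesssim\frac{\lambda^{2s}}n=(n^{1/r}t_n)^{-2s/\alpha}\to0 .
\end{equation}

We conclude by Stein's argument \cite{St}. Choose $O(1/|E|)$ points $y_j\in B(0,1)$ at random, so that $E^*=\bigcup(E+y_j)$ has measure $\gtrsim1$. Let $F=\sum\pm f(\cdot-y_j)$ with independent random signs. At each point of $E^*$, the inequality $\mathfrak MF\ge1$ has probability at least $1/2$. The expectation of $\|F\|_{H^s}^2$ tends to zero by \eqref{ratio}. We can therefore choose the signs so that $\|F\|_{H^s}\to0$ while
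\[
|\{x\in B(0,2):\mathfrak MF(x)\ge1\}|\gtrsim1 .
\]
If \eqref{seq} held, Banach's principle would make $\mathfrak M$ continuous in measure at $0\in H^s$. This is a contradiction.\qed

\begin{proof}[Proof of Corollary \ref{plane}]
The positive assertions follow from Theorem \ref{main} by density. If $s<r\alpha/(3r+2)$, choose $r'\in(0,r)$ with $s\le r'\alpha/(3r'+2)$. The sequence $n^{-1/r}$ is convex and does not belong to $\ell^{r',\infty}$, so \eqref{seq} fails by Theorem \ref{nec}. Letting $r\to\infty$ gives the negative assertion in (i).
\end{proof}

\end{document}
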